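\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\title[Blow-up with a modified transport velocity]{Finite time blow-up for Navier--Stokes equations with a modified transport velocity}
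\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35B44}
\keywords{Navier--Stokes equations, Leray regularization, blow-up, controllability.}

\begin{document}

\begin{abstract}
We study the system obtained from the three-dimensional Navier--Stokes equations by replacing the advecting velocity $u$ with $Mu$, where $M$ is a fixed linear operator with divergence-free range. It obeys the global and the local energy identity, and it is globally regular whenever $M$ gains half a derivative. We show that this threshold is sharp: for every $0\le s<1/2$ there is a Calder\'on--Zygmund operator $M$ which gains $s$ derivatives, and for which a smooth compactly supported datum blows up in finite time, without forcing and at the self-similar rate.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the system
\begin{equation}\tag{NS$_M$}\label{eq:NSM}
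\begin{cases}
\de_t u+b\cdot\nabla u+\nabla p=\Delta u,\qquad \dv u=0\\
b=Mu\\
u(0)=u_0
\end{cases}
\end{equation}
in $\R^3$, where $M$ is a linear operator which does not depend on time. We say that $M$ has \emph{order $-s$} if $Mu$ is divergence-free and
\[
\|Mu\|_{H^{m+s}}\le C_m\|u\|_{H^m},\qquad \forall m\ge0,
\]
for all divergence-free $u$. The identity gives the Navier--Stokes equations, and a mollifier gives the regularization of Leray \cite{Ler}. For any such $M$, smooth solutions satisfy
\begin{equation}\label{eq:local}
\de_t\frac{|u|^2}{2}+\dv\Big(\frac{|u|^2}{2}\,b+pu\Big)=\Delta\frac{|u|^2}{2}-|\nabla u|^2 .
\end{equation}
Our main result determines how much smoothing must be added to this structure in order to guarantee regularity.

\begin{theorem}\label{thm:main}
Let $0\le s<1/2$. There exist an operator $M$ of order $-s$ and a divergence-free $u_0\in C_c^\infty(\R^3)$ with the following properties:
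\begin{enumerate}
\item The smooth solution of \eqref{eq:NSM} has a finite maximal time of existence $T$.
\item There is $C>0$ such that, for all $t\in[0,T)$,
\[
\frac{1}{C(T-t)^{(1+s)/2}}\le\|u(t)\|_{L^\infty}\le\frac{C}{(T-t)^{(1+s)/2}},\qquad \|Mu(t)\|_{L^\infty}\le\frac{C}{(T-t)^{1/2}}.
\]
\item The kernel of $M$ satisfies $|\nabla^m_{x,y}M(x,y)|\le C_m|x-y|^{-3-m}\min\{1,|x-y|^s\}$ for all $m\ge0$. In particular $M$ is a Calder\'on--Zygmund operator, and is bounded on $L^q$ for $1<q<\infty$.
\end{enumerate}
\end{theorem}

For $s\ge1/2$ all smooth solutions are global, by a short energy estimate which we recall in Proposition~\ref{prop:WP}. This exponent is familiar from the Leray-$\alpha$ model and its fractional versions \cite{CHOT,OT,Ali}, and it has been improved by a logarithm in \cite{BMR}. To our knowledge it was not known whether \eqref{eq:NSM} can blow up for any $M$ of nonpositive order.

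Models which share some structure with the Navier--Stokes equations, and nevertheless blow up, have a long history. The equations of \cite{MS,GP} have no energy identity. The dyadic model of \cite{Che} and the radial model of \cite{PS} have one, but blow up for parameters which correspond to higher dimensions. Scheffer \cite{Sch} constructed singular fields which obey the local energy inequality, at the price of a force. Singularities driven by a smooth force have recently been announced for the Navier--Stokes equations themselves; see \cite{CIV} for related results.

The closest result to ours is the theorem of Tao \cite{Tao1}, who replaced the bilinear operator $B(u,v)=\PP(u\cdot\nabla v)$ by an average of operators obtained from it by applying rotations, dilations and Fourier multipliers of order zero to both arguments and to the output. The averaged equation keeps the global energy identity, and has a Type II singularity. It is however no longer a transport equation with a pressure, and \eqref{eq:local} is lost. The freedom to modify the output is essential in that construction, since it reduces the equation to a chain of ODEs. This left open whether the transport structure, together with the energy identities and harmonic analysis, could be enough for regularity. Theorem~\ref{thm:main} shows that it is not: our operator is $B(Mu,v)$, with only the first argument changed. Moreover, for $s=0$ the singularity is of Type I. For the inviscid problem, blow-up with a modified Biot--Savart law was obtained in \cite{Tao2}.

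As in \cite{Tao1,Tao2}, our operator is not translation invariant. The theorem does not decide the regularity problem for Fourier multipliers $M$, and in particular for $M=I$.

There are two difficulties. A drift acts on the whole solution, so that the dynamics cannot be confined to a few modes per scale. Also, the drift which concentrates the solution has a complicated dependence on time, and this has to be produced by a linear operator which has none. The proof has four steps:
\begin{enumerate}
\item We show that the inviscid equation $\de_tf+\PP(b\cdot\nabla f)=0$, with $b$ as a control, is approximately controllable on spheres of $L^2$ (cf.~Theorem~\ref{thm:control}). This is an effect of the pressure.
\item On a small and very thin box all smooth fields are nearly proportional. Hence one control transfers all of them to a given profile at a much smaller scale (cf.~Theorem~\ref{thm:transfer}).
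\item A small vortex in the drift leaves a trace in $u$ which is proportional to its strength and to $\nabla u$. A linear operator can therefore multiply, and can run the control as a polynomial feedback (cf.~Theorem~\ref{thm:feedback}).
\item We place a copy of this device at every scale $\lambda^{-k}$, and prove that each copy starts the next one (cf.~Theorem~\ref{thm:cascade}).
\end{enumerate}
The plan of a delayed and then abrupt transfer from each scale to the next is due to Tao \cite{Tao1}. The use of commutators in the first step is classical in control theory (see \cite{AS} for fluids), and the third step is a relative of Carleman's device \cite{Car} of treating monomials as new unknowns.

\section{The evolution generated by \texorpdfstring{\eqref{eq:NSM}}{the system}}

We denote by $\HH$ the space of divergence-free fields in $L^2(\R^3;\R^3)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$, and by $\PP$ the orthogonal projection onto $\HH$. We set $\HH^\infty=\HH\cap\bigcap_mH^m$, $(\nabla f)_{ij}=\de_jf_i$, and $B_r=B_r(0)$.

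\begin{proposition}\label{prop:WP}
Let $M$ have order $-s$ with $s\ge0$, and let $u_0\in\HH^\infty$. Then \eqref{eq:NSM} has a unique maximal solution $u\in C^1([0,T);\HH^\infty)$. If $T<\infty$, then $\int_0^T\|Mu\|_{L^\infty}^2\dd t=\infty$. If $s\ge1/2$, then $T=\infty$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:WP}]
The local theory for the Navier--Stokes equations in $H^1$, including persistence of regularity, uses only Sobolev product estimates and applies unchanged. It is thus enough to bound $\|\nabla u\|$. When we test with $-\Delta u$, the nonlinear term is at most $\|b\|_{L^\infty}\|\nabla u\|\|\Delta u\|$, which gives the continuation criterion. If $s\ge1/2$, after an integration by parts it is at most
\[
\|\nabla b\|_{L^3}\|\nabla u\|_{L^3}^2\le C\|u\|_{H^1}\|\nabla u\|\|\Delta u\|,
\]
and $\|u\|_{H^1}^2$ is integrable on bounded time intervals by \eqref{eq:local}.
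\end{proof}

We shall often use that, for a smooth bounded divergence-free drift $b$,
\begin{equation}\label{eq:L2}
\de_tw+\PP(b\cdot\nabla w)-\Delta w=\PP F\quad\Longrightarrow\quad \|w(t)\|\le\|w(t')\|+\int_{t'}^t\|F\|,
\end{equation}
regardless of the size of $b$. Away from the drift we use the following standard estimate.

\begin{lemma}\label{lem:interior}
Let $v$ be divergence-free, and let $\curl v$ solve the heat equation in $B_{2r}(x)\times(t-1,t]$, where $r\le1$. Then on $B_r(x)$ we have, for all $m\ge0$,
\begin{align*}
|\nabla^m\curl v(t)|&\le C_{m,r}\|v\|_{L^2(B_{2r}(x)\times(t-1,t))},\\
|\nabla^mv(t)|&\le C_{m,r}\big(\|v\|_{L^2(B_{2r}(x)\times(t-1,t))}+\|v(t)\|_{L^2(B_{2r}(x))}\big).
\end{align*}
\end{lemma}

The first bound is interior regularity for the heat equation, and the second follows from it and from $\Delta v=-\curl\curl v$. If $v$ vanishes on $B_{2r}(x)$ at time $0$, we extend it by zero to negative times, so that the lemma applies for all $t\ge0$.

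\section{Commutators yield controllability}

Let $D$ be a bounded convex open set. For a divergence-free $b\in C_c^\infty(D)$, the skew-symmetric operator $A_bf=\PP(b\cdot\nabla f)$ generates an orthogonal group on $\HH$, which is strongly continuous on each $\HH\cap H^m$. Let $G_D$ be the group of finite products of operators $\e^{-A_b}$.

The group $G_D$ fixes the elements of $\HH$ which are constant on $D$. We let $\HH_D$ be their orthogonal complement, and $\Pi_D$ the orthogonal projection onto it. Then $G_D$ preserves $\HH_D$, and
\begin{equation}\label{eq:UPi}
Uf-f=(U-I)\Pi_Df,\qquad U\in G_D .
\end{equation}
The curl of an element of $\HH_D$ is supported in $\overline D$. Divergence-free fields in $C_c^\infty(D)$ have zero mean, so they belong to $\HH_D$.

\begin{theorem}\label{thm:control}
If $f,g\in\HH_D$ and $\|f\|=\|g\|$, then $\inf_{U\in G_D}\|Uf-g\|=0$.
\end{theorem}

The proof is by duality, and rests on two lemmas. Let $\mathfrak{sl}_3$ be the space of real trace-free matrices, and consider its closed subset
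\[
\Sigma=\Big\{p\otimes q-\tfrac13(p\cdot q)I:\ p\in\mathbb S^2,\ q\in\R^3\Big\}.
\]
It consists of the $A\in\mathfrak{sl}_3$ such that $A-\nu I$ has rank at most one for some real $\nu$. The first lemma is a statement about locally linearly dependent operators (cf.~\cite{BS}).

\begin{lemma}\label{lem:algebra}
Let $A\in\mathfrak{sl}_3\setminus\Sigma$ and $A'\in\mathfrak{sl}_3$. If $\det(k,Ak,A'k)=0$ for all $k\in\R^3$, then $A'$ is a multiple of $A$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:algebra}]
The identity extends to $k\in\mathbb C^3$. A multiple eigenvalue of $A$ is real, so all complex eigenspaces of $A$ are lines. Off these lines $A'k=\alpha(k)k+\beta(k)Ak$, where $\alpha,\beta$ are holomorphic and homogeneous of degree zero. Holomorphic functions extend across analytic sets of codimension two. Hence $\alpha,\beta$ are continuous at the origin, and thus constant. Taking traces gives $\alpha=0$.
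\end{proof}

\begin{definition}
A field $g\in\HH^\infty$ is \emph{generic} if the set $Z=\{x\in D:\nabla g(x)\in\Sigma\}$ is countable.
\end{definition}

The projections of generic fields are dense in $\HH_D$. Indeed, for $g\in\HH^\infty$ the map
\[
D\times\mathbb S^2\times\R^3\ni(x,p,q)\mapsto p\otimes q-\tfrac13(p\cdot q)I-\nabla g(x)\in\mathfrak{sl}_3
\]
acts between manifolds of dimension $8$. By Sard's theorem there are arbitrarily small $A\in\mathfrak{sl}_3$ with discrete preimage. It suffices to add to $g$ a small element of $\HH^\infty$ which equals $Ax$ on $D$.

\begin{lemma}\label{lem:rigid}
Let $g$ be generic, and let $h\in\HH_D$ satisfy $\langle h,Ug\rangle\le\langle h,g\rangle$ for all $U\in G_D$. Then $h$ is a multiple of $\Pi_Dg$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Let $b,c\in C_c^\infty(D)$ be divergence-free. For each $t$, the function $t'\mapsto\langle h,\e^{tA_b}\e^{t'A_c}\e^{-tA_b}g\rangle$ is maximal at $0$, so that $\langle h,\e^{tA_b}A_c\e^{-tA_b}g\rangle=0$. Evaluating this and its derivative at $t=0$ gives
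\[
\langle h,A_cg\rangle=0,\qquad\langle h,[A_b,A_c]g\rangle=0 .
\]
With $\QQ=I-\PP$ and $[b,c]=b\cdot\nabla c-c\cdot\nabla b$, we have
\[
[A_b,A_c]g=A_{[b,c]}g-\PP\big(b\cdot\nabla\QQ(c\cdot\nabla g)-c\cdot\nabla\QQ(b\cdot\nabla g)\big),
\]
and therefore
\begin{equation}\label{eq:symm}
\int h\cdot\big(b\cdot\nabla\QQ(c\cdot\nabla g)\big)\dd x=\int h\cdot\big(c\cdot\nabla\QQ(b\cdot\nabla g)\big)\dd x .
\end{equation}
By bilinearity this holds for complex $b,c$ as well.

Let $F=\nabla g$, and let $F'=\nabla h$ in the sense of distributions. Fix a unit vector $k$, vectors $p,q\perp k$, and $\vartheta_1,\vartheta_2\in C_c^\infty(D)$. By taking curls we find divergence-free fields
\[
b=\e^{-i\tau k\cdot x}\big(\vartheta_1p+O(\tau^{-1})\big),\qquad c=\e^{i\tau k\cdot x}\big(\vartheta_2q+O(\tau^{-1})\big)
\]
with fixed compact supports in $D$, where the remainders are measured in any $H^m$. Since $\QQ$ has symbol $\xi\otimes\xi/|\xi|^2$,
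\[
\QQ(c\cdot\nabla g)=\e^{i\tau k\cdot x}\big(\vartheta_2(k\cdot Fq)k+O(\tau^{-1})\big),
\]
and similarly for $\QQ(b\cdot\nabla g)$. We write both sides of \eqref{eq:symm} in divergence form, so that the phases cancel, and let $\tau\to\infty$. This gives
\[
(k\cdot F'p)(k\cdot Fq)=(k\cdot F'q)(k\cdot Fp)\qquad\text{in }\mathcal D'(D).
\]
Equivalently, $\det(k,F^Tk,F'^Tk)=0$ for all $k$. The coefficients of this cubic in $k$ form a linear system for $F'\in\mathfrak{sl}_3$ with smooth coefficients. By Lemma~\ref{lem:algebra}, its kernel at each point of $D\setminus Z$ is spanned by $F$. Hence $\nabla h=\nu\nabla g$ on $D\setminus Z$, for a scalar distribution $\nu$.

Taking curls yields $\nabla\nu\times\nabla g_i=0$ for each $i$. As $\nabla g$ has rank at least two on the connected open set $D\setminus Z$, the distribution $\nu$ is a constant. Thus $h-\nu g$ is constant almost everywhere in $D$, and $h=\nu\Pi_Dg$.
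\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
We may assume $\|f\|=1$. The closed convex hull $\mathcal C$ of $G_Df$ is weakly compact and invariant under $G_D$. The function
\[
\sigma(g)=\sup_{U\in G_D}\langle Uf,g\rangle=\max_{h\in\mathcal C}\langle h,g\rangle
\]
is $1$-Lipschitz on $\HH_D$. If the unit vector $g$ is the projection of a generic field, then by Lemma~\ref{lem:rigid} the maximum is attained at $h=\sigma(g)g$. Therefore
\[
\sigma(g')\ge\sigma(g)\langle g,g'\rangle,\qquad\forall g'\in\HH_D,
\]
and by density this holds for all unit $g\in\HH_D$. We now argue as in the quantum Zeno effect \cite{AV}. Dividing a great circle arc from $f$ to $g$ into $n$ equal parts, we get $\sigma(g)\ge\cos^n(\pi/n)\,\sigma(f)\to1$, which is the claim.
\end{proof}

\section{Thin boxes yield a single control}

From now on $\gamma=1+s\in[1,3/2)$. For $\lambda>1$ we set
\[
(\cS f)(x)=\lambda^{-\gamma}f(x/\lambda),\qquad\text{so that}\qquad\|\cS f\|=\lambda^{3/2-\gamma}\|f\| .
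\]
The control in Theorem~\ref{thm:control} depends on the state, which we will know only approximately. The next result removes this dependence.

\begin{theorem}\label{thm:transfer}
Let $g\in C_c^\infty(\{x_1<-2\})$ be divergence-free and nonzero, and let $\eps>0$. For all large $\lambda$ there are a box $D\subset B_{1/2}\cap\{x_1<-2/\lambda\}$ and $U\in G_D$ such that, for every $f\in\HH^\infty$ and with $a=\de_3f_1(0)$,
\begin{align}
\|\cS\Pi_Df\|&\le|a|\|g\|+\eps\|\nabla f\|_{C^1(B_1)},\label{eq:transfer1}\\
\sup_{x\in\R^3}\|\cS(Uf-f)-ag\|_{L^2(B_2(x))}&\le\eps\|\nabla f\|_{C^1(B_1)}.\label{eq:transfer2}
\end{align}
\end{theorem}

Note that
\begin{equation}\label{eq:min}
\|\Pi_Df\|=\min\{\|F\|:\ F\in\HH,\ F-f\text{ is constant on }D\}.
\end{equation}
In particular $\Pi_D(Ax)$ is well defined for $A\in\mathfrak{sl}_3$.

\begin{lemma}\label{lem:box}
Let $L\ge1$ and $Q=(-L^{-2},0)\times(-1,1)\times(-L,L)$. With absolute constants,
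\[
\|\Pi_Q(x_3e_1)\|\gtrsim L^{3/2},\qquad\|\Pi_Q(Ax)\|\lesssim L^{1/2}|A|\quad\text{if }A\in\mathfrak{sl}_3,\ A_{13}=0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
Let $F\in\HH$ equal $x_3e_1$ plus a constant on $Q$. Set
\[
P(x)=\chi(x_1)(1-|x_2|)_+\,x_3(1-|x_3|/L)_+,
\]
where $\chi$ is supported in $[-2,1]$ and interpolates linearly the values $0,-1,1,0$ at $-2,-L^{-2},0,1$. Then $\int_Q\nabla P=0$, and $\int_QF\cdot\nabla P=\int_Qx_3\de_1P=L^3/3$. Since $\int_{\R^3}F\cdot\nabla P=0$ and $\|\nabla P\|_{L^2(\R^3\setminus Q)}\lesssim L^{3/2}$, the first bound follows from \eqref{eq:min}.

For the second, write $Ax=A_{12}x_2e_1+f$, where $f_1=0$ on $\{x_1=0\}$. We have
\[
x_2e_1=\curl\big(\tfrac12x_2^2e_3\big),\qquad f=\curl\Big(0,\int_0^{x_1}f_3,-\int_0^{x_1}f_2\Big).
\]
We cut off the first potential at unit distance from $Q$, and obtain a bounded field on a set of volume $O(L)$. We cut off the second on the concentric double of $Q$, and obtain a field of size $O(L|A|)$ on a set of volume $O(L^{-1})$. We conclude again by \eqref{eq:min}.
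\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Fix $L$ large, let $\varphi_Q=\Pi_Q(x_3e_1)$, and define $r$ by
\[
\lambda^{3/2-\gamma}r^{5/2}\|\varphi_Q\|=\|g\| .
\]
As $\lambda\to\infty$ we have $r\to0$, because $\gamma<3/2$, and $\lambda r\to\infty$. Set $D=rQ-2\lambda^{-1}e_1$ and $\varphi=\Pi_D(x_3e_1)$. Then $\|\cS\varphi\|=\|g\|$. For large $\lambda$ the field $\cS^{-1}g$ is supported in $D$, so Theorem~\ref{thm:control} provides $U\in G_D$ with $\|\cS U\varphi-g\|\le\eps/4$.

Let $\|\nabla f\|_{C^1(B_1)}\le1$. The field $\tilde f=f-f(0)-\nabla f(0)x$ is $O(L^2r^2)$ on $B_{10Lr}$, and is the curl of $-x\times\int_0^1t\tilde f(tx)\dd t$. Cutting off this potential gives $\|\Pi_D\tilde f\|\lesssim(Lr)^{7/2}$. Together with Lemma~\ref{lem:box}, this yields
\[
\|\cS(\Pi_Df-a\varphi)\|\lesssim(L^{-1}+L^2r)\|g\|,
\]
and the left side is at most $\eps/4$ if first $L$ and then $\lambda$ is large. This proves \eqref{eq:transfer1}. By \eqref{eq:UPi} we also get
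\[
\|\cS(Uf-f)-ag+a\cS\varphi\|\le3\eps/4 .
\]
Finally, $\cS\varphi$ is a translate of the $L^2$-normalized dilation of a fixed function by the factor $\lambda r\to\infty$. Hence $\sup_x\|\cS\varphi\|_{L^2(B_2(x))}\to0$, and \eqref{eq:transfer2} follows.
\end{proof}

\subsection{The profile and the constants}\label{sub:constants}
Let $\psi\ge0$ be a nonzero smooth function supported in the unit ball centered at $(-6,6,6)$, and set
\[
g=(\de_2\psi,-\de_1\psi,0),\qquad H(x,\tau)=\de_2\de_3\e^{\tau\Delta}\psi=\de_3(\e^{\tau\Delta}g)_1=e_2\cdot\curl\e^{\tau\Delta}g .
\]
For $x\in B_1$, the function $H(x,\cdot)$ is a positive superposition of functions $\tau^{-7/2}\e^{-|x-y|^2/4\tau}$ with $|x-y|>8$. Hence $\de_\tau H>0$ on $B_1\times(0,4]$. We put $H=0$ for $\tau\le0$, normalize $\psi$ by $H(0,1)=3$, and choose $d\in(0,1/4)$ and $\tau_0\in(0,1)$ such that, with $x_*=de_1$,
\begin{equation}\label{eq:H}
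|H(x_*,\tau)-H(0,\tau)|\le\tfrac1{20}\quad\text{for }\tau\le4,\qquad H(x_*,\tau_0)\le\tfrac14 .
\end{equation}
We set
\[
c_0=\min_{[\tau_0,4]}\de_\tau H(x_*,\cdot),\qquad\eta=\min\{c_0/8,1/20\},\qquad K=10\|g\| .
\]
We then apply Theorem~\ref{thm:transfer} with $\eps$ small, and with $\lambda\ge8/d$ large in terms of all the preceding quantities. Write $U=\e^{-A_{\beta_l}}\cdots\e^{-A_{\beta_1}}$, and let
\[
\beta(x,\theta)=\sum_{i=1}^l\alpha_i(\theta)\beta_i(x),
\]
where the $\alpha_i\in C_c^\infty(0,1)$ have integral one and successive disjoint supports. The propagator $U(\theta)$ of $\de_\theta f+\PP(\beta\cdot\nabla f)=0$ satisfies $U(\theta)\in G_D$ and $U(1)=U$.

Below, constants denoted by $c$ depend only on $g,d,\gamma$. Those denoted by $C$ may also depend on $\lambda$ and $\beta$. Unless stated otherwise, neither depends on the parameters introduced in the next section.

\section{Small vortices yield nonlinear feedback}

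\subsection{The operator}
Let $\zeta\in C_c^\infty(B_1)$ be radial with integral one, and let
\[
\Theta=\curl(\zeta e_2),\qquad\Xi=\nu_0\,\de_2\curl\Theta .
\]
We have $\hat\Theta=i\hat\zeta\,(-\xi_3,0,\xi_1)$ and $\hat\Xi=i\nu_0\hat\zeta\,\xi_2(|\xi|^2e_2-\xi_2\xi)$. By Plancherel's theorem and symmetry, for every matrix $A$,
\begin{equation}\label{eq:kappa}
-\int(A\Theta)\cdot\e^{\sigma\Delta}\Delta\Xi\dd y=\kappa(\sigma)(A_{13}-A_{31}),
\end{equation}
where $\kappa(\sigma)$ is a nonzero multiple of $\nu_0\int\xi_1^2\xi_2^2|\xi|^2\e^{-\sigma|\xi|^2}|\hat\zeta|^2\dd\xi$. We fix $\nu_0$ so that $\int_0^\infty\kappa=1$.

The operator depends on an integer $N$, polynomials $p_i(y)=\sum_{j=0}^Np_{ij}y^j$ for $1\le i\le l$, distinct points $y_0,\dots,y_{N-1}\in B_{r_0}(x_*)$, and radii $\rho<r_0<d/16$ and $R>1$. Define
\begin{gather*}
\Theta_j=\rho\,\Theta\Big(\frac{x-y_j}{\rho}\Big),\qquad\phi_{j+1}=\rho^{-6}(\Delta\Xi)\Big(\frac{x-y_j}{\rho}\Big),\qquad0\le j<N,\\
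\phi_0=\Delta\curl\Big[r_0^{-3}\zeta\Big(\frac{x-x_*}{r_0}\Big)e_2\Big].
\end{gather*}
Let $P_R$ be the Fourier multiplier $\chi(R\xi)$, where $\chi\in C_c^\infty$ is radial and equals one near the origin. We set
\begin{equation}\label{eq:M0}
z_j[f]=\langle f,(I-P_R)\phi_j\rangle,\qquad M_0f=\sum_{i=1}^l\sum_{j=0}^Np_{ij}z_j[f]\,\beta_i+\sum_{j=0}^{N-1}z_j[f]\,\Theta_j,
\end{equation}
and
\begin{equation}\label{eq:M}
Mu=\sum_{k\ge0}b_k,\qquad b_k(x)=\lambda^k(M_0\cS^ku)(\lambda^kx).
\end{equation}

\begin{lemma}\label{lem:M}
The operator $M$ has order $-s$ and satisfies part (3) of Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:M}]
Write $F^{(k)}=\lambda^{3k/2}F(\lambda^k\cdot)$. Then $M$ is a finite sum of operators
\[
u\mapsto\sum_{k\ge0}\lambda^{-ks}\langle u,\Phi^{(k)}\rangle\Psi^{(k)},
\]
where $\Psi\in C_c^\infty$ is divergence-free, and $\Phi$ is a Schwartz function with $\hat\Phi=0$ near the origin. If $\hat F\in L^1\cap L^\infty$, then $|\langle F^{(j)},F^{(k)}\rangle|\lesssim\lambda^{-3|j-k|/2}$, so the $F^{(k)}$ form a Bessel sequence. Applying this to $(-\Delta)^{-m/2}\Phi$, to $(-\Delta)^{(m+s)/2}\Psi$ and to $\Psi$ gives the Sobolev bounds. The derivatives of order $m$ of the kernel are bounded by a multiple of $\sum_{k\ge0}\lambda^{k(3+m-s)}(1+\lambda^k|x-y|)^{-4-m}$, which gives (3).
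\end{proof}

\subsection{Levels and stages}
Let $u$ be the solution of \eqref{eq:NSM} on $[0,T)$ with $u_0=g$. By \emph{level $k$ variables} we mean that $u$ and $b$ are replaced by
\[
\lambda^{-k\gamma}u(\lambda^{-k}x,\lambda^{-2k}t)\qquad\text{and}\qquad\lambda^{-k}b(\lambda^{-k}x,\lambda^{-2k}t),
\]
and likewise for their parts, with no change of notation. This preserves the first equation in \eqref{eq:NSM}, and in these variables $b_k=M_0u$. The drifts $b_j$ with $j<k$ vanish on $B_2$, and those with $j\ge k$ are supported in $B_{1/2}$. On the ball $O=B_{d/2}(x_*)$ the whole drift equals $\sum_jz_j\Theta_j$, where $z_j(t)=z_j[u(t)]$.

Still in level $k$ variables, we define
\begin{equation}\label{eq:vY}
v_k(t)=-\int_0^t\e^{(t-t')\Delta}\PP\Big(\sum_jz_j\Theta_j\cdot\nabla u\Big)(t')\dd t',\qquad Y_k(t)=e_2\cdot\curl(u-v_k)(x_*,t).
\end{equation}
The curl of $u-v_k$ solves the heat equation in $O$, and $u-v_k$ vanishes there initially.

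The signal $Y_k$ will start the control at level $k$. Let $t_{-1}=0$ and
\[
t_k=\inf\{t\in[t_{k-1},T):Y_k(t)\ge1\},\qquad n(t)=\#\{k\ge0:t_k<t\},\qquad\mu_k(t)=\lambda^{-(k-n(t))_+},
\]
with $\inf\emptyset=\infty$. We call $\{n(t)=k\}$ the $k$th \emph{stage}. Since $u$ is smooth, $Y_k\to0$ as $k\to\infty$, uniformly on compact subsets of $[0,T)$. Hence $n(t)$ is finite. The weights $\mu_k$ are nondecreasing and left continuous.

Let $b^{<k}=\sum_{j<k}b_j$, and let $u^{<k}$ solve the linear equation with drift $b^{<k}$ and datum $g$. We set $w_{-1}=u^{<0}=\e^{t\Delta}g$ and $w_k=u^{<k+1}-u^{<k}$, so that
\begin{equation}\label{eq:w}
\de_tw_k+\PP(b^{<k+1}\cdot\nabla w_k)-\Delta w_k=-\PP(b_k\cdot\nabla u^{<k}),\qquad w_k(0)=0,\qquad k\ge0 .
\end{equation}
By \eqref{eq:L2}, $\|u-u^{<k}\|\le\int_0^t\|b-b^{<k}\|\|\nabla u\|_{L^\infty}$. This decays faster than any power of $\lambda^{-k}$, uniformly on compact subsets of $[0,T)$. In particular $u=\sum_{k\ge-1}w_k$.

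Let $\|\cdot\|_{(k)}$ be the $L^2$ norm in level $k$ variables. For $t_*<T$ we set, in the original time variable,
\[
\NN(t_*)=\max\Big\{\sup_{k\ge0}\frac{|\{t\le t_*:n(t)=k\}|}{3\lambda^{-2k}},\ \sup_{k\ge-1}\sup_{t\le t_*}\frac{\|w_k(t)\|_{(k+1)}}{K\mu_k(t)^3}\Big\}.
\]
Each term is continuous in $t_*$, because $\mu_k$ only jumps upwards, and the terms tend to zero locally uniformly as $k\to\infty$. So $\NN$ is continuous, and $\NN(0)=1/10$.

The main result of this section says that $b_k$ runs the control $\beta$, with $Y_k$ as its clock.

\begin{theorem}\label{thm:feedback}
Let $\delta_0,\delta\in(0,1/4)$. The parameters in \eqref{eq:M0} can be chosen so that the following holds. If $\NN(t_*)\le1$, then for all $k\ge0$ and $t\le t_*$ we have, in level $k$ variables,
\begin{equation}\label{eq:feedback}
\|b_k-\bar b_k\|_{L^\infty}+\|v_k\|\le\delta\mu_k^3,\qquad\text{where}\quad\bar b_k=\frac{\dot Y_k}{\delta_0}\,\beta\Big(x,\frac{Y_k-1}{\delta_0}\Big).
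\end{equation}
\end{theorem}

We first collect the consequences of the hypothesis.

\begin{lemma}\label{lem:coarse}
Let $\NN(t_*)\le1$ and $t\le t_*$. In level $k$ variables we have
\begin{gather}
\int_0^t\mu_k^5\le C\mu_k(t)^3,\qquad\|u-u^{<k}\|\le2K\lambda^{\gamma-3/2}\mu_k^3,\label{eq:fine}\\
|\nabla^mw_j|\le c_m\ell_j^{-\gamma-m}\mu_j^3\quad\text{on }B_{\ell_j},\qquad\ell_j=\lambda^{k-1-j},\quad j<k,\quad m\ge0,\label{eq:wj}
\end{gather}
and, on $B_1$,
\begin{equation}\label{eq:coarse}
|\nabla^mu^{<k}|\le c_m,\qquad|\nabla u^{<k}|\le C\mu_k^2,\qquad|\nabla^{m+3}u^{<k}|\le C_m\mu_k^3 .
\end{equation}
Moreover, if $\phi$ is a sum of third derivatives of test functions, then
\begin{equation}\label{eq:low}
|\langle u,P_R\phi\rangle|\le C_\phi R^{-\gamma}\mu_k^3 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
The stage $j\le k$ contributes at most $3\lambda^{-3(k-j)}$ to the integral, and the later stages have total length at most one. The second bound in \eqref{eq:fine} is the sum over $j\ge k$ of
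\begin{equation}\label{eq:wL2}
\|w_j\|\le K\ell_j^{3/2-\gamma}\mu_j^3 .
\end{equation}
Estimate \eqref{eq:wj} is Lemma~\ref{lem:interior} in level $j+1$ variables. We sum it over $j<k$. This gives the first bound in \eqref{eq:coarse}, and also the third, since
\begin{equation}\label{eq:mu}
\mu_j\le\lambda\max\{1,\ell_j\}\mu_k .
\end{equation}
For the second we may assume $n=n(t)\le k$. Then the $j$th term is at most $C\mu_k^2\lambda^{2(j-n)-3(j-n)_+}$, which is summable.

Finally, $P_R\phi$ is a sum of third derivatives of functions $\Phi$ with $|\nabla^m\Phi|\lesssim R^{-3-m}(1+|x|/R)^{-10}$ for $m\le3$. If $\ell_j\le R$, we use $|\langle w_j,P_R\phi\rangle|\lesssim R^{-9/2}\|w_j\|$. If $\ell_j>R$, we split $\Phi$ with a cutoff adapted to $B_{\ell_j}$. In the inner part we integrate by parts and use \eqref{eq:wj}. The third derivatives of the outer part have norm $O(\ell_j^{-9/2})$, and we use \eqref{eq:wL2}. Both parts are $O(\ell_j^{-3-\gamma}\mu_j^3)$. Summing with \eqref{eq:wL2} and \eqref{eq:mu} gives \eqref{eq:low}.
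\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:feedback}]
We fix $k$ and write $\mu,v,Y$ for $\mu_k,v_k,Y_k$. Let $\tilde u=u-v$ and $O'=B_{d/4}(x_*)$. As long as $\|v\|\le\mu^3$, we can apply Lemma~\ref{lem:interior} on $O$ to $\tilde u-u^{<k}$. With \eqref{eq:fine} and \eqref{eq:coarse}, and since time derivatives of $\curl\tilde u$ are powers of the Laplacian, we get on $O'$
\begin{equation}\label{eq:Cstar}
|\nabla\tilde u|+|Y|\le C_*\mu^2,\qquad|\nabla^2\tilde u|\le C_*,\qquad|\nabla^4\tilde u|+|\nabla^5\tilde u|+|\dot Y|+|\ddot Y|\le C_*\mu^3 .
\end{equation}
It is important that $C_*$ does not depend on the parameters in \eqref{eq:M0}. We may thus choose $N$ and the polynomials so that
\begin{equation}\label{eq:poly}
C_*\sum_i\|\beta_i\|_{L^\infty}\sup_{|y|\le C_*}\Big|p_i(y)-\frac1{\delta_0}\alpha_i\Big(\frac{y-1}{\delta_0}\Big)\Big|\le\frac\delta2 .
\end{equation}
We will show that $z_j$ is close to $Y^j\dot Y$. In the rest of the proof $C'$ may also depend on $N$. We write $o(1)$ for quantities which, for fixed $r_0$ and $y_j$, can be made small by choosing first $\rho$ and then $1/R$ small, uniformly in $k$ and $t$.

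Assume that on $[0,t]$
\begin{equation}\label{eq:boot}
\|v\|\le\mu^3,\qquad|z_j|\le(C_*^{j+1}+1)\mu^3,\quad0\le j\le N .
\end{equation}
This holds strictly at time zero by \eqref{eq:low}, since $u(0)=0$ on $O$.

We first estimate $v$. Let $\Gamma=\sup_{[0,t]}\mu^{-2}\|\nabla u\|_{L^\infty(O')}$. The source in \eqref{eq:vY} is bounded by $C'\rho\Gamma\mu^5$, and is supported in a set of volume $C'\rho^3$. We use \eqref{eq:fine} and the bound
\[
\|\nabla\e^{\sigma\Delta}\PP F\|_{L^\infty}\lesssim\min\{\sigma^{-1/2}\|F\|_{L^\infty},\sigma^{-2}\|F\|_{L^1}\}
\]
to obtain $\|v\|\le C'\rho^{5/2}\Gamma\mu^3$ and $\|\nabla v\|_{L^\infty}\le C'\rho^2\Gamma\mu^5$. Hence $\Gamma\le C_*+C'\rho^2\Gamma$, and for small $\rho$
\begin{equation}\label{eq:vsmall}
\Gamma\le2C_*,\qquad\|v\|+\|\nabla v\|_{L^\infty}\le C'\rho^2\mu^3 .
\end{equation}

Let $E_j=\sup_{[0,t]}\mu^{-3}|z_j-Y^j\dot Y|$. The pairing $\langle\tilde u,\phi_0\rangle$ is an average of $e_2\cdot\Delta\curl\tilde u$ over $B_{r_0}(x_*)$. So \eqref{eq:Cstar}, \eqref{eq:vsmall} and \eqref{eq:low} give
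\begin{equation}\label{eq:E0}
E_0\le C'r_0+o(1).
\end{equation}
Next, $\Delta\Xi$ is a combination of fifth derivatives of $\zeta$, whence
\[
|\langle\tilde u,\phi_{j+1}\rangle|\le C\rho^2\|\nabla^5\tilde u\|_{L^\infty(O')}=o(1)\mu^3 .
\]
By \eqref{eq:low} it follows that $z_{j+1}=\langle v,\phi_{j+1}\rangle+o(1)\mu^3$. We set $z_i=0$ for negative times and $t_\sigma=t-\rho^2\sigma$. A change of variables in \eqref{eq:vY} gives
\[
\langle v(t),\phi_{j+1}\rangle=-\sum_i\int_0^\infty z_i(t_\sigma)\int\big(\nabla u(y_i+\rho y,t_\sigma)\Theta(y)\big)\cdot\big(\e^{\sigma\Delta}\Delta\Xi\big)\Big(y+\frac{y_i-y_j}{\rho}\Big)\dd y\dd\sigma .
\]
Here $|\e^{\sigma\Delta}\Delta\Xi|\lesssim(1+\sigma)^{-4}$, so the terms with $i\ne j$ are $o(1)\mu^3$ by dominated convergence. In the term $i=j$ we replace $\nabla u$ by $\nabla\tilde u(x_*,t_\sigma)$, with an error at most $C'r_0\mu^3$. By \eqref{eq:kappa} and \eqref{eq:Cstar}, what remains is
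\[
\int_0^\infty\kappa(\sigma)(z_jY)(t_\sigma)\dd\sigma=(Y^{j+1}\dot Y)(t)+O\big(C'(E_j+\rho^2)\mu^3\big).
\]
The same argument applies at all earlier times, and therefore
\begin{equation}\label{eq:Ej}
E_{j+1}\le C'E_j+C'r_0+o(1).
\end{equation}

By \eqref{eq:E0} and \eqref{eq:Ej}, all the $E_j$ are as small as we wish if $r_0$, $\rho$ and $1/R$ are chosen small in this order. With \eqref{eq:vsmall}, this strictly improves \eqref{eq:boot}, which by continuity holds up to $t_*$. Now \eqref{eq:feedback} follows from \eqref{eq:M0}, \eqref{eq:poly}, \eqref{eq:vsmall} and $\|\Theta_j\|_{L^\infty}\lesssim\rho$.
\end{proof}

\section{The cascade}

We take $\delta_0$ and $\delta$ small in terms of $\lambda$ and $\beta$, and fix $M$ by Theorem~\ref{thm:feedback}.

\begin{theorem}\label{thm:cascade}
If $\NN(t_*)\le1$, then $\NN(t_*)\le2/3$. Moreover, $t_k-t_{k-1}\ge\tau_0\lambda^{-2k}$ and $Y_k\ge1$ on $[t_k,t_*]$ whenever $k\ge0$ and $t_k\le t_*$.
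\end{theorem}

Let us first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (3) is Lemma~\ref{lem:M}. By continuity $\NN\le1$ on $[0,T)$. Every $t<T$ belongs to some stage, so $T\le\sum_k3\lambda^{-2k}<\infty$. This is part (1).

For part (2) we allow constants to depend on $M$. By \eqref{eq:feedback} and \eqref{eq:Cstar}, in the original variables
\begin{equation}\label{eq:bsup}
\|b_k\|_{L^\infty}\le C\lambda^k\mu_k^3,\qquad\text{and hence}\qquad\|Mu(t)\|_{L^\infty}\le C\lambda^{n(t)} .
\end{equation}
Proposition~\ref{prop:WP} then shows that $n(t)$ is unbounded, so that all stages occur. The two-sided bound on their lengths implies that $T-t$ is comparable to $\lambda^{-2n(t)}$. It remains to see that $\|u(t)\|_{L^\infty}$ is comparable to $\lambda^{\gamma n}$, where $n=n(t)$.

Let $w$ be either $w_j$ with $0\le j<n$, in level $j$ variables, or $u-u^{<n}$, in level $n$ variables. Up to time $t$ it is bounded in $L^2$, and it solves the equation in \eqref{eq:L2} with zero datum, a bounded drift, and a bounded source supported in $B_1$. The bounds are uniform, by \eqref{eq:bsup} and Lemma~\ref{lem:coarse}. The operator $\e^{\sigma\Delta}\PP\dv$ has norm $O(\sigma^{-7/8})$ from $L^2$ to $L^4$ and from $L^4$ to $L^\infty$. Two applications of Duhamel's formula on unit time intervals give $\|w\|_{L^\infty}\le C$. Summing, $\|u(t)\|_{L^\infty}\le C\lambda^{\gamma n}$.

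If $n\ge1$, then $Y_{n-1}(t)\ge1$. In level $n-1$ variables, the bound on second derivatives in \eqref{eq:Cstar} gives a positive lower bound for $\|u-v_{n-1}\|_{L^2(O)}$ which depends only on $C_*$ and $d$. As $\|v_{n-1}\|\le\delta$ is small, we get $\|u(t)\|_{L^\infty}\ge\lambda^{\gamma n}/C$. On the stage $n=0$ this follows from continuity, since $u(t)\ne0$ by uniqueness.
\end{proof}

\subsection{Each level starts the next}
Assume $\NN(t_*)\le1$. All statements below refer to times $t\le t_*$. Let $t_{-1}'=0$, let $t_k'$ be the first time at which $Y_k=1+\delta_0$, and set $J_k=[t_k,t_k']\cap[0,t_*]$. A time which is not reached by $t_*$ is taken to be $+\infty$.

\begin{lemma}\label{lem:step}
For every $k\ge0$ the following hold.
\begin{enumerate}
\item[(a)] The drift $\bar b_k$ vanishes outside $J_k$, and $Y_k\ge1$ after $t_k$. In the original time variable, $|J_k|\le c\delta_0\lambda^{-2k}$, $t_k\ge t_{k-1}'+\tau_0\lambda^{-2k}$, and the $k$th stage has length at most $2\lambda^{-2k}$.
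\item[(b)] $\|w_k\|_{(k+1)}\le\frac12K\mu_k^3$.
\item[(c)] There is $a_k\in[1/2,2]$ such that, in level $k+1$ variables and with $g_k=a_k\mathbf 1_{t>t_k'}\e^{(t-t_k')\Delta}g$, we have on $B_1$
\[
|\curl(w_k-g_k)|+|\Delta\curl(w_k-g_k)|\le\eta\ \text{ for all }t,\qquad|\nabla(w_k-g_k)|\le\eta\ \text{ for }t>t_k' .
\]
\end{enumerate}
\end{lemma}

Theorem~\ref{thm:cascade} follows at once from (a) and (b).

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Statements (b) and (c) hold for $k=-1$, with $a_{-1}=1$. We assume the lemma for all indices below $k$, and work in level $k$ variables. Here $o(1)$ denotes a quantity which tends to zero with $\delta_0+\delta$, for fixed $\lambda$ and $\beta$.

\smallskip
\emph{Step 1: the clock.} Let $\tau=t-t_{k-1}'$. Since $\NN(t_*)\le1$, we have $\tau\le4$. Write
\[
u-v_k=w_{k-1}+\sum_{j\le k-2}w_j+(u-u^{<k}-v_k).
\]
By \eqref{eq:wj}, the derivatives of orders one to three of the middle sum are at most $c\lambda^{-2}$ on $B_1$. By Lemma~\ref{lem:interior}, \eqref{eq:fine} and \eqref{eq:feedback}, those of the last term are at most $c(\lambda^{\gamma-3/2}+\delta)$ at $x_*$. So (c) for $k-1$ gives, for large $\lambda$,
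\begin{gather}
|Y_k-a_{k-1}H(x_*,\tau)|+|\dot Y_k-a_{k-1}\de_\tau H(x_*,\tau)|\le2\eta,\label{eq:Yk}\\
|\de_3u_1^{<k}(0,t)-a_{k-1}H(0,\tau)|\le2\eta\qquad\text{if }\tau>0 .\label{eq:ak}
\end{gather}
By the choices in Section~\ref{sub:constants}, we have $Y_k<1$ for $\tau\le\tau_0$, $\dot Y_k\ge c_0/4$ for $\tau\ge\tau_0$, and $Y_k>5/4$ for $\tau\ge1$. Thus $Y_k$ crosses $[1,1+\delta_0]$ at most once. It does so monotonically, in time at most $4\delta_0/c_0$, and while $\tau_0<\tau<1$. The $k$th stage has length at most $1+c\lambda^2\delta_0\le2$. This proves (a).

For $t\le t_k$ we have $\|b_k\|_{L^\infty}\le\delta\mu_k^3$. Hence \eqref{eq:w}, \eqref{eq:L2} and Lemma~\ref{lem:coarse} yield
\begin{equation}\label{eq:before}
\|w_k(t)\|\le C\delta\int_0^t\mu_k^5\le C\delta\mu_k(t)^3,\qquad t\le t_k .
\end{equation}
If $t_k=\infty$, this gives (b), and also (c) by Lemma~\ref{lem:interior}. Otherwise let
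\[
f=u^{<k}(t_k),\qquad a_k=\de_3f_1(0).
\]
Since $Y_k(t_k)=1$, we infer from \eqref{eq:Yk}, \eqref{eq:ak} and \eqref{eq:H} that $|a_k-1|\le\frac1{10}+4\eta\le\frac3{10}$. In particular, errors in the amplitude do not accumulate from level to level.

\smallskip
\emph{Step 2: the transfer.} For $t\ge t_k$ all the $\bar b_j$ with $j<k$ vanish, so that
\begin{equation}\label{eq:quiet}
\|b^{<k+1}-\bar b_k\|_{L^\infty}\le2\delta .
\end{equation}
For the same reason, \eqref{eq:w} shows that $\|\de_tw_j\|_{H^{-2}}\le C$ for $j<k$ and $t\ge t_k$, in level $j+1$ variables. We interpolate with the local $H^8$ bound from \eqref{eq:wj}, rescale, and sum over $j$, to get
\begin{equation}\label{eq:frozen}
\|\nabla u^{<k}(t)-\nabla f\|_{L^\infty(B_{1/2})}\le C\delta_0^{1/2},\qquad t\in J_k .
\end{equation}

Let $W(\theta)=U(\theta)f-f$. It solves $\de_\theta W+\PP(\beta\cdot\nabla W)=-\PP(\beta\cdot\nabla f)$ with $W(0)=0$, so $\|W\|_{H^2}\le C$ by \eqref{eq:coarse}. By \eqref{eq:UPi} and \eqref{eq:transfer1},
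\begin{equation}\label{eq:Wsize}
\|\cS W(\theta)\|\le2\big(\tfrac{13}{10}\|g\|+c\eps\big)\le3\|g\| .
\end{equation}
On $J_k$ we set $\theta(t)=(Y_k(t)-1)/\delta_0$, so that $\bar b_k=\dot\theta\,\beta(\cdot,\theta)$ and $\dot\theta>0$. The difference $w_k-W(\theta(t))$ solves the equation in \eqref{eq:L2}, with drift $b^{<k+1}$ and source
\[
\Delta W-(b^{<k+1}-\bar b_k)\cdot\nabla W-(b_k-\bar b_k)\cdot\nabla u^{<k}-\bar b_k\cdot\nabla(u^{<k}-f).
\]
The first three terms are bounded in $L^2$, and $|J_k|\le c\delta_0$. The last has norm $O(\delta_0^{1/2})$ in $L^1(J_k;L^2)$, by \eqref{eq:frozen} and $\int_{J_k}\dot\theta\le1$. Together with \eqref{eq:before}, this gives
\begin{equation}\label{eq:during}
\|w_k(t)-W(\theta(t))\|=o(1),\qquad t\in J_k .
\end{equation}

Now let $V=\mathbf 1_{t>t_k'}\e^{(t-t_k')\Delta}W(1)$. After $t_k'$ the difference $w_k-V$ has the source $-b^{<k+1}\cdot\nabla V-b_k\cdot\nabla u^{<k}$, of norm at most $C\delta$ by \eqref{eq:quiet} and \eqref{eq:feedback}. The remaining time is at most $4$, so
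\begin{equation}\label{eq:after}
\|w_k(t)-V(t)\|=o(1),\qquad t>t_k' .
\end{equation}
Since $\mu_k=1$ for $t>t_k$, the estimates \eqref{eq:before} and \eqref{eq:Wsize}--\eqref{eq:after} prove (b).

\smallskip
\emph{Step 3: the new profile.} We pass to level $k+1$ variables. As $W(1)\in\HH_D$, the curl of $\cS W(1)$ is supported in $\{x_1\le-2\}$, and so is $g$. Consequently the curls of $V$ and $g_k$ solve the heat equation in $B_2$ for all times, including across $t_k'$. The same is true of $w_k$.

The norm $\|w_k-V\|$ is $o(1)$ outside $J_k$. On $J_k$, which has length $o(1)$, it is bounded. By Lemma~\ref{lem:interior}, the quantities in (c) are $o(1)$ when $g_k$ is replaced by $V$. On the other hand, \eqref{eq:transfer2}, \eqref{eq:coarse} and Minkowski's inequality give
\[
\|V(t)-g_k(t)\|_{L^2(B_2)}\le c\eps\qquad\text{for all }t .
\]
Applying Lemma~\ref{lem:interior} once more, the quantities in (c) are at most $c\eps+o(1)$. The constant $c$ does not depend on $\eps$, $\lambda$ or $\beta$, so we may assume that $\eps$ was chosen in Section~\ref{sub:constants} with $c\eps\le\eta/2$. This proves (c) and completes the induction.
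\end{proof}

\end{document}
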